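# Breaking the $D^{\Theta(f)}$ Barrier for CONGEST Algorithms against Byzantine Edges

Claude

*Autonomous unpublished manuscript*

## Abstract

Edge connectivity $2f+1$ has long been known to be necessary and sufficient for computing in the presence of $f$ byzantine edges. The price in rounds is much less understood. On general graphs of diameter $D$, the known CONGEST compilers have overhead $D^{\Theta(f)}$, both for static adversaries [Hitron and Parter, DISC 2021] and for mobile ones [Fischer and Parter, PODC 2023]. We show that the exponential dependence on $f$ can be removed in the static setting.

- **Broadcast and Aggregation.** Both take $D\cdot\mathrm{poly}(f,\log n)$ rounds against $f$ static byzantine edges, on every $(2f+1)$ edge-connected graph.
- **An Optimal Compiler.** Every $r$-round algorithm can be made resilient in $O(rfD)+D\cdot\mathrm{poly}(f,\log n)$ rounds, and the term $rfD$ is necessary.
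- **Static vs. Mobile.** Consequently, there are graphs on which broadcast takes $\mathrm{polylog}\,n$ rounds against a static adversary and $\Omega(n/\log n)$ rounds against a mobile adversary with the same $f$.

The algorithms are randomized. They use no preprocessing and no knowledge of the topology or of $D$. The adversary is computationally unbounded and sees every message and every coin tossed so far.

## 1 Introduction

A byzantine edge may replace the messages that cross it by arbitrary ones. Following Dolev [Dol82], Pelc [Pel92] showed that $f$ such edges can be tolerated exactly when the network is $(2f+1)$ edge-connected. The adversary is *static* if it uses the same $f$ edges throughout, and *mobile* if it may choose new ones in every round. Hitron and Parter [HP21a] asked for the round cost of static resilience in arbitrary topologies. Fischer and Parter [FP23] asked how this cost compares with that of mobile resilience. Both lead to the following question.

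**Question 1.1.** *Must the cost of tolerating $f$ byzantine edges in the CONGEST model be exponential in $f$? Does the answer depend on whether the adversary can move?*

**Static Adversaries.** Parter and Yogev [PY19] used cycle covers to compile algorithms against one byzantine edge. Hitron and Parter gave deterministic broadcast algorithms that take $\widetilde O(D^2)$ rounds for $f=1$ and $(fD\log n)^{O(f)}$ rounds in general [HP21a]. They also gave compilers with overhead $D^{O(f)}n^{o(1)}$ for constant $f$ [HP21b]. With unbounded messages, broadcast takes only $O(fD\log n)$ rounds [HP21a].

There is a structural reason for this gap. In some graphs, any $2f+1$ edge-disjoint paths between two given nodes include one of length $(D/f)^{\Omega(f)}$ [HP21b]. Network coding avoids this obstacle for passive eavesdroppers [HPY22]. To our knowledge, no bound polynomial in $f$ and $D$ was known for byzantine edges in general graphs.

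**Mobile Adversaries.** Given the topology or a fault-free preprocessing phase, [FP23] obtains overhead $D^{\Theta(f)}\log n$ against mobile adversaries. Under the same assumptions and with connectivity $\Omega(f\log n)$, it obtains overhead near-linear in the depth of a tree packing. That depth can also be exponential in $f$. Much better bounds are known for expanders and cliques [FP23, FP25]. For general graphs, the known static and mobile bounds have the same form.

### 1.1 New Results

**Resilience against Static Adversaries.** In the *aggregation* problem, every node holds an input of $b$ words of $O(\log n)$ bits. All nodes must learn the combination of the inputs under a given commutative and associative operation. Broadcast, leader election and consensus are special cases.

**Theorem 1.2 (Resilient Aggregation).** *On every $(2f+1)$ edge-connected graph, aggregation with $b\le\mathrm{poly}(n)$ can be solved w.h.p. against an $f$-static byzantine adversary in $bD\cdot\mathrm{poly}(f,\log n)$ rounds. The nodes need not know the topology or $D$, and they all stop in the same round.*

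For every $f\le\mathrm{polylog}\,n$, broadcast therefore takes $\widetilde O(D)$ rounds. This is new already for $f=1$. When we simulate a whole algorithm, the polynomial factor becomes an additive term.

**Theorem 1.3 (Static Compiler).** *In the same setting, let $\mathcal A$ be an $r$-round CONGEST algorithm, where $r\le\mathrm{poly}(n)$ is known. Then $\mathcal A$ can be simulated w.h.p. against an $f$-static byzantine adversary in $O(rfD)+D\cdot\mathrm{poly}(f,\log n)$ rounds.*

**Theorem 1.4 (Optimality).** *For all $f\ge1$ and $D,r\ge4$, there is a $(2f+1)$ edge-connected graph of diameter at most $D$ and a problem on it with the following properties. It can be solved in $r$ fault-free rounds. Solving it with probability $2/3$ against an $f$-static adversary takes $\Omega(rfD)$ rounds, even if the nodes know the topology and the faulty edges.*

Thus, once $r$ exceeds a fixed polynomial in $f$ and $\log n$, the worst-case overhead of static resilience is $\Theta(fD)$.

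**The Cost of Mobility.** No such compiler exists for mobile adversaries. Lower bounds of the following kind for dynamic link failures go back to Chlebus, Diks and Pelc [CDP96], and similar graphs appear in [CPT20, HP21b]. We include the short proof for completeness.

**Theorem 1.5.** *For all integers $f\ge1$ and $a\ge2$, there is a $(2f+1)$ edge-connected graph with $(2f+2)(a^f+1)$ nodes and diameter at most $2fa$, on which broadcasting one bit with probability $2/3$ against an $f$-mobile adversary takes at least $a^f$ rounds.*

Theorems 1.3–1.5 and the mobile compiler of [FP23] answer Question 1.1. The static overhead is $\Theta(fD)$, while the mobile overhead lies between $(D/f)^{\Omega(f)}$ and $D^{O(f)}\log n$. Taking $a=2$ gives the separation stated in the abstract, with $f=\Theta(\log n)$ and $D=O(\log n)$.

**Limitations.** Unlike the deterministic algorithms of [HP21a], ours need coins that the adversary cannot see before they are tossed. Whether a deterministic $\mathrm{poly}(f,D,\log n)$ bound exists remains open. The polynomial in $f$ and $\log n$ has a large degree, which we do not optimize. As usual in CONGEST, local computation is not charged.

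### 1.2 Technical Overview

**Trust First, Audit Later.** Disjoint paths are long because every edge is treated as a suspect at all times. We instead trust most edges provisionally, let many paths share them, and check afterwards whether they behaved. An edge that is caught is *marked* and is not trusted again. A static adversary can be caught at most $2f$ times, once at each endpoint of a faulty edge. Hence the majority of $4f+1$ attempts is correct. This outer loop is in the spirit of dispute control [BH06].

The difficulty is that an audit also travels over edges. We arrange the trusted edges in $O(f\log n)$ levels and audit them from the highest level down. The audit of a level relies on the lower levels, and their audits cover all earlier traffic, including the audits above them. The lowest level that cheats is therefore audited correctly.

**Why Every Level Makes Progress.** An edge $e$ can be trusted if no $f-1$ other untrusted edges cut all of its short detours. Partition the trusted subgraph into $k$ clusters of radius $O(fD)$. Since $G$ has diameter $D$, each cluster can be made to meet $2f+1$ untrusted edges, so there are at least $(f+\frac12)k$ of these. On the other hand, a random-order argument shows that only about $fk$ of them lack the required detours. The argument is related to the blocking sets of Bodwin and Patel [BP19]. The difference between $f+\frac12$ and $f$ lets us trust an $\Omega(1/f)$ fraction of the remaining edges at each level. The radius is the same at all levels, so path lengths do not multiply.

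**Unknown Topology.** The levels must be built while the adversary is active. As in [HP21a], we run fault-free procedures on a fixed family of edge samples defined by the identifiers. A node believes an outcome only if no $f$ edges hit all the samples that produced it. The covering families used there [WY13, KP21] must contain a *prescribed* path, which makes their size exponential in $f$. Our samples only need to contain *some* detour for a fraction of the edges, and polynomially many suffice.

The audits use the sparse-recovery idea of [FP23]. We show that even an audit controlled by the adversary marks few edges. After the last level only $\mathrm{poly}(f,\log n)$ edges remain untrusted, and a second family of samples handles them.

### 1.3 Preliminaries

**The Model.** The network is a simple $n$-node graph $G=(V,E)$ of diameter $D$ and edge connectivity at least $2f+1$, where $f\ge1$. Identifiers lie in $\{1,\dots,N\}$ with $N=\mathrm{poly}(n)$. As in [HP21a, FP23], a node knows $f$, $N$, its own identifier and those of its neighbors. All nodes start together. In each round, a message of a fixed length $O(\log n)$ crosses every edge in each direction, with silence encoded as a special message. All our procedures follow fixed schedules, and a malformed message is read as a default one.

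The adversary knows the graph, the inputs, all messages, and each coin as soon as it is tossed. It *corrupts* an edge in a round if it changes a message on that edge. An $f$-mobile adversary corrupts at most $f$ edges per round. An $f$-static adversary corrupts at most $f$ distinct edges during the whole execution, and may choose them adaptively. We write $F$ for this set. The term w.h.p. means with probability $1-n^{-c}$, for any desired constant $c$.

**Pairs and Samples.** A *pair* is a set of two identifiers. We identify the pairs, and in particular the edges, with distinct integers in $\{1,\dots,N^2\}$. A *sample* is a set of pairs. If a sample is fixed in advance, both endpoints of an edge know whether it belongs to the sample. For $U\subseteq E$ and a sample $X$, let
$$G[U,X]=\bigl(V,\ (E\setminus U)\cup(E\cap X)\bigr).$$

**Observation 1.6** (see [HP21a]). *If deleting at most $s$ edges leaves $G$ connected, the remaining graph has diameter at most $(s+1)(2D+1)$.*

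Indeed, a BFS tree of $G$ breaks into at most $s+1$ pieces, each of diameter at most $2D$.

### 1.4 Useful Tools

Fix a prime field $\mathbb F$ of size $N^{\Theta(1)}$, with a sufficiently large exponent.

**Sketches.** Let $z$ be a vector indexed by pairs, with entries in $\mathbb F^5$. Its sketch is
$$\mathrm{sk}(z)=\Bigl(\sum_e e^i z(e)\Bigr)_{i=0}^{2f-1}.$$
This is a linear map whose value has $O(f)$ words. Since Vandermonde matrices are invertible, it is injective on vectors with at most $f$ nonzero entries. To *decode* a sketch is to return the support of the unique such vector that has this sketch, or $\emptyset$ if there is none.

**Digests.** Fix an interval of $\mathrm{poly}(n)$ past rounds and an edge $e=uv$ with $u<v$. Each endpoint $w$ lists, round by round, the message from $u$ to $v$ and the message from $v$ to $u$, as $w$ saw them. It reads these bits as the coefficients of a polynomial $\tau_w$ over $\mathbb F$. Thus $\tau_u\ne\tau_v$ if and only if $e$ was corrupted in the interval.

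Now $u$ and $v$ draw uniform $\alpha\in\mathbb F$ and $\beta\in\mathbb F$, respectively, and send them over $e$. Let $\alpha'$ and $\beta'$ be the values received. The *signed digests* of $e$ are
$$\sigma_u(e)=(1,\alpha,\beta',\tau_u(\alpha),\tau_u(\beta')),\qquad \sigma_v(e)=-(1,\alpha',\beta,\tau_v(\alpha'),\tau_v(\beta)).$$

**Lemma 1.7.** *Signed digests are nonzero. If $e\notin F$, then $\sigma_u(e)+\sigma_v(e)=0$. W.h.p., if $e$ was corrupted in the interval, then $\sigma_u(e)+\sigma_v(e)\neq0$.*

*Proof.* The first two claims are immediate. A zero sum forces $\alpha'=\alpha$ and $\tau_u(\alpha)=\tau_v(\alpha)$. The polynomials are fixed before $\alpha$ is drawn. If they differ, this happens with probability at most $\mathrm{poly}(n)/|\mathbb F|$. ∎

**Lemma 1.8** (Moore bound [AHL02]). *A graph with average degree $x\ge2$ and no cycle of length at most $2t$ has at least $(x-1)^t$ vertices.*

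**Roadmap.** Section 2 constructs the two families of samples. Section 3 proves Theorem 1.2, Section 4 proves Theorem 1.3, and Section 5 proves the lower bounds.

## 2 Two Families of Samples

Both families are independent of $G$. Their defining properties can be checked by exhaustive search, so all nodes compute the same families without communication.

### 2.1 Samples that Contain Short Detours

Let $\Delta\ge1$ be a guess for the diameter, and set
$$\varepsilon=\frac1{40f},\qquad \ell=2\Bigl\lceil\frac{\ln N}{\varepsilon}\Bigr\rceil,\qquad \rho=2(2f+1)\Delta,\qquad h=\ell(4\rho+1).$$

**Definition 2.1.** Let $\mathcal X$ be a family of samples, let $U\subseteq E$, and let $F$ be a set of at most $f$ edges. An edge $e=uv\in U\setminus F$ is *blocked* if there is a set $F_e$ of at most $f$ pairs, with $e\in F_e$, such that
$$\mathrm{dist}_{G[U,X]}(u,v)>h\quad\text{for every }X\in\mathcal X\text{ disjoint from }F\cup F_e .$$

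**Lemma 2.2 (Detour Family).** *There is a family $\mathcal X$ of $\mathrm{poly}(f,\log N)$ samples, depending only on $f$ and $N$, with the following property. For every $(2f+1)$ edge-connected $G$ of diameter at most $\Delta$, and all $U$ and $F$, at most $(1-\frac1{6f})|U|$ edges are blocked.*

We first cluster the graph $H=(V,E\setminus U)$.

**Lemma 2.3.** *If $D\le\Delta$, then $V$ can be partitioned into $k$ clusters such that any two nodes of a cluster are at distance at most $4\rho$ in $H$, and either $k=1$ or $k\le 2|U|/(2f+1)$.*

*Proof.* Choose a maximal set of centers whose pairwise distances in $H$ exceed $2\rho$. Assign each node to a center within distance $2\rho$. The $H$-balls of radius $\rho$ around the centers are disjoint. For $k\ge2$, it suffices to show that each ball contains at least $2f+1$ endpoints of $U$-edges, counted with multiplicity.

Suppose the ball is a whole component of $H$. Then at least $2f+1$ edges of $G$ leave it, and they all belong to $U$.

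Otherwise, $H$ has a shortest path $x_0,\dots,x_{\rho+1}$ starting at the center. For $i=0,\dots,2f$, the nodes $x_{2\Delta i}$ and $x_{2\Delta i+\Delta+1}$ are at distance $\Delta+1$ in $H$. A shortest path between them in $G$ must therefore use an edge of $U$. The first such edge has an endpoint $y_i$ within $H$-distance $\Delta-1$ of $x_{2\Delta i}$. The nodes $y_0,\dots,y_{2f}$ are distinct and lie in the ball. ∎

**The Construction.** Let $\theta=\varepsilon/f$ and $p=\lceil\varepsilon^{-1}\ln(1/\varepsilon)\rceil$. Give each pair $x$ an independent *time* $g(x)\in\{1,2,\dots\}$ with $\Pr[g(x)>t]=(1-\theta)^t$. For sets $F,F'$ of at most $f$ pairs and $e\in F'\setminus F$, define two events:

- $C(F)$: every pair in $F$ has time greater than $p$.
- $C(F,F',e)$: the event $C(F)$ holds, $g(e)\le p$, and $g(e)<g(x)$ for all $x\in F'\setminus\{e\}$.

We have $\Pr[C(F)]\ge(1-\theta)^{fp}\ge e^{-2\varepsilon p}\ge\varepsilon^2/2$. Conditioning on $C(F)$ leaves the times outside $F$ independent, and the pairs of $F'\cap F$ cannot violate the second event. Hence
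$$\Pr[C(F,F',e)\mid C(F)]\ \ge\ \sum_{t=1}^p\theta(1-\theta)^{t-1}(1-\theta)^{t(f-1)}
=\theta(1-\theta)^{f-1}\,\frac{1-(1-\theta)^{fp}}{1-(1-\theta)^f}\ \ge\ \frac{(1-\varepsilon)^2}{f}.$$
The last step uses $(1-\theta)^f\ge1-f\theta=1-\varepsilon$ and $(1-\theta)^{fp}\le\varepsilon$.

There are $N^{O(f)}$ such events, each of probability $\Omega(\varepsilon^2/f)$. By the Chernoff bound, there is a multiset $\mathcal G$ of $O(f^2\varepsilon^{-4}\log N)$ time functions in which the frequency of each event is within a factor $1\pm\varepsilon$ of its probability. Times above $p$ may be replaced by $p+1$. Let $\mathcal G_F$ be the nonempty multiset of functions in $\mathcal G$ that satisfy $C(F)$. Then
$$\Pr_{g\in\mathcal G_F}[C(F,F',e)]\ \ge\ \frac{(1-\varepsilon)^3}{(1+\varepsilon)f}\ \ge\ \frac{1-4\varepsilon}{f}.\tag{1}$$

Next, let $\mathcal Y$ consist of the sets $\{x: x\not\equiv a \pmod \pi\}$, where $\pi$ is one of the first $\lceil2\ell\log_2N\rceil+1$ primes and $0\le a<\pi$. For every set $P$ of at most $\ell$ pairs and every $e\notin P$, some $Y\in\mathcal Y$ contains $P$ and omits $e$. This holds because the nonzero integer $\prod_{x\in P}(e-x)$ has at most $2\ell\log_2N$ prime divisors.

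Finally, let
$$\mathcal X=\bigl\{\{x\in Y: g(x)\le t\}\ :\ g\in\mathcal G,\ Y\in\mathcal Y,\ 1\le t\le p\bigr\}.$$
Its size is $\mathrm{poly}(f,\log N)$.

*Proof of Lemma 2.2.* Let $B$ be the set of blocked edges, and fix a witness $F_e$ for each $e\in B$. For $g\in\mathcal G_F$, let $B_g$ be the set of edges $e\in B$ for which $g$ satisfies $C(F,F_e,e)$. View $B_g$ as a multigraph on the $k$ clusters of Lemma 2.3.

We claim that $B_g$ has no cycle of length at most $\ell$, where loops and parallel edges count as cycles. Suppose it has one. Let $e=uv$ be an edge of the cycle with the largest time $t\le p$, and let $P$ be the set of its other edges. Choose $Y\in\mathcal Y$ that contains $P$ and omits $e$, and put $X=\{x\in Y:g(x)\le t\}$. Then $X$ contains $P$. It is disjoint from $F\cup F_e$, since it omits $e$ and every other pair of that set has time greater than $t$. Following $P$, and crossing each cluster by a shortest path in $H$, gives a $u$–$v$ walk in $G[U,X]$ of length at most $\ell(4\rho+1)=h$. This contradicts the choice of $F_e$.

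If $k=1$, every edge is a loop. Then all the sets $B_g$ are empty, and (1) gives $B=\emptyset$.

If $k\ge2$, then $|B_g|\le(1+\varepsilon)k$. Otherwise Lemma 1.8 would give $k\ge(1+2\varepsilon)^{\ell/2}>N$. Averaging over $g\in\mathcal G_F$, and using (1) and Lemma 2.3, we get
$$|B|\le\frac{1+\varepsilon}{1-4\varepsilon}\,fk\le(1+6\varepsilon)\frac{2f}{2f+1}|U|\le\Bigl(1+\frac{3}{20f}\Bigr)\Bigl(1-\frac1{3f}\Bigr)|U|\le\Bigl(1-\frac1{6f}\Bigr)|U|.\qquad∎$$

### 2.2 Samples that Restore Connectivity

The next lemma is a sampling argument in the style of Karger [Kar99]. It allows the avoided set to contain all but one edge of a cut.

**Lemma 2.4 (Connecting Family).** *For every $s\ge1$, there is a family $\mathcal Z$ of $\mathrm{poly}(s,f,\log N)$ samples with the following property. Let $G$ be $(2f+1)$ edge-connected, let $U\subseteq E$ have size at most $s$, and let $W$ be a set of at most $2f$ pairs. Then some $Z\in\mathcal Z$ is disjoint from $W$ and makes $G[U,Z]$ connected.*

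*Proof.* Let $t=\lceil10\ln(2s)\rceil$. Let $Z$ be the union of $t+1$ independent batches, each containing every pair independently with probability $1/(2f)$. With probability at least $4^{-(t+1)}$, all batches miss $W$. Condition on this event. Start from $(V,E\setminus U)$, which has at most $s+1$ components, and add the batches one at a time.

Suppose there are currently $c\ge3$ components. Call a component *poor* if fewer than $f/2$ of the $G$-edges leaving it lie outside $W$. A poor component is left by more than $3f/2$ edges of $W$. These edges have at most $4f$ endpoints in total, so at most two components are poor.

Fix $c-2$ components that are not poor. The next batch contains an edge leaving any one of them with probability at least $1-e^{-1/4}>1/5$. If this happens for $y$ of them, the number of components drops by at least $y/2$. So each batch multiplies the expectation of $\max(c-2,0)$ by at most $0.9$.

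After $t$ batches this expectation is at most $1/2$, so with probability at least $1/2$ at most two components remain. If there are two, some edge between them lies outside $W$, and the last batch contains it with probability $1/(2f)$. In total, $Z$ succeeds with probability at least $4^{-(t+1)}/(4f)=1/\mathrm{poly}(s,f)$.

Success depends only on $W$ and on the multigraph obtained by contracting the components of $(V,E\setminus U)$, with its at most $s$ edges labeled by pairs. There are $2^{O((s+f)\log(sN))}$ such instances. By a union bound, $\mathrm{poly}(s,f,\log N)$ independent copies of $Z$ handle all of them with positive probability. ∎

## 3 Resilient Aggregation

We first give an algorithm $\mathsf{Try}(\Delta)$ for a guess $\Delta\le\mathrm{poly}(n)$, which may be too small. Section 3.3 removes the guess. Let $R=\Theta(\log N)$ with a large constant, and set
$$J=\lceil12f\ln N\rceil,\qquad \mu=4f^2(4f+1)JR|\mathcal X|,\qquad s=6f(\mu+f)+1,\qquad L=(s+1)(2\Delta+1).$$
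Let $\mathcal Z$ be the family of Lemma 2.4 for this $s$. The quantities $J,\mu,s,|\mathcal X|,|\mathcal Z|$ are all $\mathrm{poly}(f,\log n)$ and do not depend on $\Delta$.

### 3.1 Sub-Procedures

In each of the following two procedures, every node regards some of its edges as *active*. Unless stated otherwise, it sends and listens only on those.

**Procedure $\mathsf{Forest}$.** This is the clustering of Miller, Peng and Xu [MPX13]. Let $\gamma=1/(4h+2)$, and let $d=\Theta(h\log N)$ with a large constant. Each node $v$ draws an integer $\delta_v\ge0$ with $\Pr[\delta_v\ge i]=(1-\gamma)^i$. At time $d-\min(\delta_v,d)$, it offers its own identifier to itself.

A node *joins* at the first time it has an offer, and takes the smallest offer of that time as its *label*. The neighbor that made this offer becomes its parent. If the offer was its own, it becomes a root. In the next round it offers its label on all its active edges.

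All nodes join by time $d$. Each node then notifies its parent, and sends its label over *all* its edges, active or not. An edge is *internal at $u$* if the label that $u$ receives on it equals the label of $u$.

**Lemma 3.1.** *Run $\mathsf{Forest}$ independently $R$ times, without faults, with active graph $G'$. W.h.p., every two nodes at distance at most $h$ in $G'$ receive the same label in some run.*

*Proof.* W.h.p. no $\delta_v$ exceeds $d$, so we may ignore the truncation. The label of $w$ is then the node $c$ that maximizes $\delta_c-\mathrm{dist}_{G'}(c,w)$, with ties broken toward the smaller identifier.

Fix $u$ and $c$, and condition on all shifts except $\delta_c$. Then $c$ is the label of $u$ exactly when $\delta_c$ reaches some threshold. Given that it does, it exceeds the threshold by at least $2h+1$ with probability $(1-\gamma)^{2h+1}\ge1/2$. In that case, $c$ is the label of every node within distance $h$ of $u$. Summing over $c$, each run succeeds for $u$ with probability at least $1/2$. A union bound over $u$ completes the proof. ∎

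**Procedure $\mathsf{Collect}$.** The nodes flood the minimum identifier for $L$ rounds. Those that hear no smaller identifier become roots, and they grow disjoint BFS trees for $L$ rounds.

Each root then tests whether its tree $T$ spans $G$, using the cut test of [AGM12, KKT15]. It sends a uniform $\alpha\in\mathbb F$ down the tree and computes by convergecast
$$\sum_{u\in T}\ \sum_{e\in E:\ u\in e}\pm\alpha^{e},$$
where the sign is positive when $u$ is the smaller endpoint of $e$. The inner sum ranges over all edges of $G$ at $u$, which $u$ knows. If the result is zero, the tree aggregates its inputs and all its nodes return the aggregate. Every other node returns $\bot$.

**Lemma 3.2.** *A fault-free run of $\mathsf{Collect}$ takes $O(bL)$ rounds. W.h.p., if a node returns a value other than $\bot$, then this value is the correct aggregate and $D\le2L$. If the active graph is connected and has diameter at most $L$, no node returns $\bot$.*

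*Proof.* Edges inside $T$ cancel in the sum. Since $G$ is connected, the sum is the zero polynomial in $\alpha$ exactly when $T$ spans $V$. Its degree is at most $N^2$, so w.h.p. only a spanning tree passes the test, and that tree has depth at most $L$. Under the last hypothesis there is a single root, and its tree spans $V$. ∎

**Ideal Runs.** In our algorithm, the set of edges active at both endpoints is fixed before the coins of a run are tossed, and it is the same for all $R$ repetitions of $\mathsf{Forest}$. The *ideal run* is the fault-free run on this graph with the same coins. Lemmas 3.1 and 3.2 apply to ideal runs whatever the adversary does.

Suppose that the endpoints of every edge agree on whether it is active, and that no active edge is corrupted. Then the real run has the same trees, labels and return values as the ideal one.

There are $\mathrm{poly}(n)$ runs and digests in total. From now on, we assume that the conclusions of Lemmas 1.7, 3.1 and 3.2 hold for all digests and all ideal runs. The rest of the analysis is deterministic and holds for every $F$. In particular, it covers an adaptive choice of $F$.

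### 3.2 The Algorithm for a Given Guess

Algorithm $\mathsf{Try}(\Delta)$ consists of $4f+1$ *epochs*. A node may *mark* an incident edge and may give it a *level*. Both decisions are local to that node. Initially nothing is marked. Marks persist between epochs, while levels are erased at the start of each epoch.

> **One epoch of $\mathsf{Try}(\Delta)$.**
>
> **Phase 1: Assigning Levels.** For $j=1,\dots,J$:
> 1. For every $X\in\mathcal X$, run $\mathsf{Forest}$ $R$ times. A node regards an edge as active if it has given it a level smaller than $j$, or if the edge is in $X$. Call the results the *level-$j$ forests with sample $X$*.
> 2. Node $u$ *approves* an incident edge $e$ if $e$ has no level and no mark at $u$, and the following holds. For every set $F'\ni e$ of at most $f$ pairs, $e$ is internal at $u$ in some level-$j$ forest whose sample is disjoint from $F'$.
> 3. Neighbors exchange their approvals. Node $u$ gives $e$ level $j$ if it approves $e$ and is told that the other endpoint does too.
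>
> **Phase 2: Computing.** For every $Z\in\mathcal Z$, run $\mathsf{Collect}$. A node regards an edge as active if it has given it a level, or if the edge is in $Z$. Node $u$ *accepts* $y\ne\bot$ if, for every set $F'$ of at most $f$ pairs, some run with $Z\cap F'=\emptyset$ returned $y$ at $u$. If several values qualify, it accepts only the smallest.
>
> **Phase 3: Auditing.** For $j=J,\dots,1$, perform *audit $j$*:
> 1. Compute the signed digests of all edges, for the interval from the start of the epoch to the start of audit $j$.
> 2. Process the level-$j$ forests one by one. Node $u$ forms the vector $z_u$ that equals $\sigma_u(e)$ on the edges internal at $u$ in this forest, and zero elsewhere. The sketches $\mathrm{sk}(z_u)$ are summed up the forest. Each root decodes its sum and sends the resulting list of at most $f$ pairs down its tree. A node marks every incident edge on the list it holds.

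The traffic in a forest is scheduled by joining times, in slots of $O(f)$ rounds. A node that joined at time $t$ sends to its parent in slot $d-t$ of the upcast. It hears from its parent in slot $t$ of the downcast. Processing a forest thus takes $O(fd)$ rounds, whatever the adversary does.

After the last epoch, a node outputs the value that it accepted in at least $2f+1$ epochs. If there is no such value, it outputs $\bot$.

**Analysis.** A *violation of level $j$* is a node $u$ with an incident edge $e$ such that $u$ gave $e$ level $j$, and $e$ was corrupted between the start of the epoch and the start of audit $j$. An epoch is *clean* if it has no violation. By Step 3 of Phase 1, an edge that is not corrupted during Phase 1 has the same level at both endpoints, or has a level at neither.

The first lemma bounds the damage done by false accusations. It holds in every epoch, clean or not.

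**Lemma 3.3.** *Processing one forest marks at most $4f^2$ edges. Hence at most $\mu$ edges are marked during $\mathsf{Try}(\Delta)$.*

*Proof.* Consider the graph on $V$ formed by the parent edges outside $F$, and call its components *pieces*. Along such an edge, the child joined one step after the parent and took the parent's label. So every piece is a rooted tree with a single label. All its nodes hold the same list at the end of the downcast.

Call a piece *exposed* if it contains an endpoint of an edge of $F$. There are at most $2f$ exposed pieces. The top node of an unexposed piece is a root, and its identifier is the label of the piece. Unexposed pieces therefore have distinct labels, and at most $2f$ of them share a label with an exposed piece.

Let $T$ be any remaining piece. It consists of all nodes that have its label, and no edge of $F$ touches it. An edge that is internal at a node of $T$ therefore has both endpoints in $T$ and is internal at both. Its two signed digests cancel. So the root of $T$ obtains the zero sketch, and its list is empty.

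At most $4f$ pieces thus hold a nonempty list, and each list has at most $f$ pairs. The second claim follows because there are $(4f+1)JR|\mathcal X|$ forests. ∎

**Lemma 3.4.** *At most $2f$ epochs are not clean.*

*Proof.* In an epoch that is not clean, take a violation $(u,e)$ of the smallest level $j$. Then $e\in F$, and $e$ was not marked at $u$ when the epoch began. We show that $u$ marks $e$ in this epoch. This proves the lemma, since there are at most $2f$ choices of $(u,e)$ with $e\in F$.

Node $u$ approved $e$ at level $j$. Taking $F'=F$ in the approval rule gives a level-$j$ forest whose sample $X$ is disjoint from $F$ and in which $e$ is internal at $u$.

Consider an edge that is active in this forest at some endpoint. If it is in $X$, it is never corrupted. Otherwise it has a level $i<j$ at that endpoint. By the minimality of $j$, it is not corrupted in this epoch before audit $i$, which starts after audit $j$ ends. In both cases the edge is active at both endpoints, and it works correctly from the start of the epoch to the end of audit $j$.

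The forest is therefore that of the ideal run, and its upcast and downcast are undisturbed. Let $T$ be the tree containing $u$. Its root obtains the sketch of $z=\sum_{w\in T}z_w$.

An edge outside $F$ that is internal at a node of $T$ has both endpoints in $T$ and is internal at both, so it cancels. Hence the support of $z$ lies in $F$, and decoding returns it exactly. For $e=uv$, the entry $z(e)$ is either $\sigma_u(e)$ or $\sigma_u(e)+\sigma_v(e)$. Both are nonzero by Lemma 1.7. So $e$ is on the list, and $u$ marks it. ∎

In a clean epoch, an edge that has a level at some endpoint is not corrupted in Phases 1 and 2. The two endpoints of every edge then agree on its level. Let $U_j$ be the set of edges with no level smaller than $j$, so that $U_1=E$. A level-$j$ run of $\mathsf{Forest}$ with $X\cap F=\emptyset$ is ideal, with active graph $G[U_j,X]$. Likewise, a run of $\mathsf{Collect}$ with $Z\cap F=\emptyset$ is ideal, with active graph $G[U_{J+1},Z]$.

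**Lemma 3.5.** *If $\Delta\ge D$, then $|U_{J+1}|\le s$ in every clean epoch.*

*Proof.* Let $e=uv\in U_j\setminus F$ be unmarked at both endpoints, and not blocked with respect to $U_j$ and $F$. For every set $F'\ni e$ of at most $f$ pairs, some $X\in\mathcal X$ is disjoint from $F\cup F'$ and satisfies $\mathrm{dist}_{G[U_j,X]}(u,v)\le h$. By Lemma 3.1, $u$ and $v$ have the same label in some level-$j$ forest with sample $X$. Since $e\notin F$, it is internal at both endpoints in that forest. So both approve $e$, and it receives level $j$.

Lemmas 2.2 and 3.3 now give
$$|U_{j+1}|\le\Bigl(1-\frac1{6f}\Bigr)|U_j|+\mu+f .$$
Therefore $|U_{J+1}|\le N^2\exp(-J/(6f))+6f(\mu+f)\le s$. ∎

**Lemma 3.6.** *Algorithm $\mathsf{Try}(\Delta)$ takes a fixed number $b\Delta\cdot\mathrm{poly}(f,\log n)$ of rounds, and w.h.p. the following hold.*

1. *If a node outputs a value other than $\bot$, then this value is the correct aggregate and $D\le6(s+1)\Delta$.*
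2. *If $\Delta\ge D$, no node outputs $\bot$.*

*Proof.* Each of the $4f+1$ epochs builds and audits $JR|\mathcal X|$ forests, at a cost of $O(fd)=O(f^3\Delta\log^2N)$ rounds each. It also runs $\mathsf{Collect}$ $|\mathcal Z|$ times, at a cost of $O(bL)$ rounds each. This gives the round bound.

Suppose a node outputs $y\ne\bot$. By Lemma 3.4, it accepted $y$ in a clean epoch. Taking $F'=F$ in the acceptance rule shows that an ideal run returned $y$. By Lemma 3.2, $y$ is correct and $D\le2L\le6(s+1)\Delta$. The same argument shows that no incorrect value qualifies for acceptance in a clean epoch.

Now let $\Delta\ge D$, and consider a clean epoch and any set $F'$ of at most $f$ pairs. By Lemmas 3.5 and 2.4, some $Z\in\mathcal Z$ is disjoint from $F\cup F'$ and makes $G[U_{J+1},Z]$ connected. This graph has diameter at most $L$ by Observation 1.6. The run for $Z$ is ideal, so it returns the correct aggregate at every node. Hence all nodes accept the correct aggregate in each of the at least $2f+1$ clean epochs. ∎

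### 3.3 Unknown Diameter

*Proof of Theorem 1.2.* In iteration $i=0,1,2,\dots$, run $\mathsf{Try}(2^i)$. Each node appends to its input the index of the first earlier iteration in which its output was not $\bot$, or $\infty$ if there is none. This extra field is aggregated by taking the minimum. Let $\kappa=\lceil\log_2(6(s+1))\rceil$. A node stops after iteration $i$ if its output is not $\bot$ and the reported minimum is at most $i-\kappa$.

Let $i^*$ be the first iteration in which some node has an output other than $\bot$. By Lemma 3.6(2), $i^*\le\lceil\log_2D\rceil$. The true minimum is $\infty$ up to iteration $i^*$ and equals $i^*$ afterwards. By Lemma 3.6(1), no node stops before iteration $i^*+\kappa$, and $2^{i^*+\kappa}\ge D$. By Lemma 3.6(2), all nodes stop after that iteration, with the correct aggregate.

The last guess is $O(sD)$, so the total number of rounds is $bD\cdot\mathrm{poly}(f,\log n)$. ∎

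## 4 A Compiler with Optimal Overhead

Aggregation lets all nodes learn which edges were corrupted. They can then route around those edges and rewind, as in interactive coding [Sch92]. The nodes maintain a common set $K\subseteq F$ of known faults, which is initially empty.

**Checked Executions.** Let $\Pi$ be a fault-free protocol of known length on the graph $G-K$. The nodes run $\Pi$ and compute the signed digests of the edges in $E\setminus K$ for this interval. Each node sketches the vector of its signed digests. The nodes add up the sketches using Theorem 1.2, and decode the sum.

By Lemma 1.7, the support of the summed vector lies in $F\setminus K$. It contains every edge outside $K$ that was corrupted during $\Pi$. All nodes learn this support. If it is empty, the execution of $\Pi$ was fault-free and they keep it. Otherwise, they add the support to $K$ and discard the execution. At most $f$ executions are ever discarded.

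**The Detour Tree.** The nodes first elect the minimum identifier as a root, using aggregation. Initially, and whenever $K$ grows, they build a BFS tree of $G-K$ as follows. For $t=1,2,4,\dots$, they perform a checked execution of a $t$-round BFS, and use aggregation to test whether it reached every node. If $K$ grows in the meantime, they start over.

By Observation 1.6, this ends with a spanning tree of $G-K$ and a common bound $t=O(fD)$ on its depth. Over all values of $K$, building the trees takes $O(f^2D)$ rounds and $O(f\log n)$ aggregations.

**Simulating $\mathcal A$.** Each node fixes its coins for $\mathcal A$ at the start. To simulate one round, messages on edges outside $K$ are sent directly. The at most $2f$ messages on edges of $K$ are pipelined up the tree to the root and then broadcast down. This is a protocol on $G-K$, and it takes $O(t+f)=O(fD)$ rounds.

Split $\mathcal A$ into at most $f+1$ blocks, each of at most $\lceil r/(f+1)\rceil$ rounds. Simulate each block by a checked execution. If the execution is discarded, rebuild the tree, restore the states from the start of the block, and repeat the block.

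*Proof of Theorem 1.3.* Every execution that is kept is fault-free. By induction on the blocks, each node ends in the state it reaches in the fault-free run of $\mathcal A$ with the same coins.

There are at most $2f+1$ block executions, so at most $2r+2f+1$ rounds of $\mathcal A$ are simulated. Each costs $O(fD)$ rounds. The remaining cost is $O(f^2D)$ rounds and $O(f\log n)$ aggregations of $O(f)$ words, which is $D\cdot\mathrm{poly}(f,\log n)$. ∎

## 5 Lower Bounds

Both graphs are built from a *chain* of disjoint cliques $Q_0,\dots,Q_m$, each of size at least $2f+2$, in which consecutive cliques are completely joined. A chain is $(2f+1)$ edge-connected, and adding edges preserves this. Fix a node $x_i\in Q_i$ for each $i$. To *blank* an edge is to replace its messages by a fixed one.

### 5.1 Static Adversaries

In $r$-step pointer chasing, Alice and Bob hold functions $\phi_A,\phi_B:\{1,\dots,M\}\to\{1,\dots,M\}$. Starting from $1$, they apply $\phi_A$ and $\phi_B$ alternately, $r$ times in all, and must output the parity of the result. We use the following bound of Nisan and Wigderson [NW93] (see also [Yeh20]). A public-coin protocol with at most $r-1$ messages and error at most $1/3$ communicates $\Omega(M/r^2)-O(r\log M)$ bits.

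*Proof of Theorem 1.4.* Let $a=D-2$ and $m=fa$. Add to the chain the $f$ edges $F=\{x_0x_{ia}:1\le i\le f\}$. Every node is within distance $a/2+1$ of $x_0$, so the diameter is at most $D$. Choose the cliques so that $n\ge r$ and $n$ is sufficiently large, and let $M=n^6$.

Give $\phi_A$ to $x_0$ and $\phi_B$ to $x_m$, and require both to output the answer. Without faults, they solve the problem in $r$ rounds over the edge $x_0x_m$.

Let the adversary blank $F$ in every round. The distance between $x_0$ and $x_m$ in $G-F$ is $m$. Consider a resilient algorithm with $T$ rounds, where we may assume $T\le rm\le n^2$. Alice and Bob simulate it with public coins, as follows.

Suppose both know all messages sent by $x_0$ and $x_m$ in the first $t$ rounds. A later message of $x_m$ cannot affect what $x_0$ sends up to round $t+m$. So Alice can compute the messages of $x_0$ in rounds $t+1,\dots,t+m$, and symmetrically Bob can compute those of $x_m$. They exchange these messages and continue.

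Including the final answer, this protocol uses at most $2\lceil T/m\rceil+1$ messages and $O(Tn\log n)=O(n^3\log n)$ bits. A protocol with at most $r-1$ messages needs $\Omega(n^4)$ bits. Hence $2\lceil T/m\rceil+1\ge r$, which gives $T\ge m(r-3)/2=\Omega(rfD)$. ∎

### 5.2 Mobile Adversaries

*Proof of Theorem 1.5.* Take a chain with $m=a^f$ and cliques of size $2f+2$. For every $j=1,\dots,f$ and $0\le i<a^{f-j}$, add the *shortcut* $x_{ia^j}x_{(i+1)a^j}$. Writing indices in base $a$ shows that every node is within distance $f(a-1)+1\le fa$ of $x_0$. So the diameter is at most $2fa$.

Let $x_0$ be the source. Exactly $f$ shortcuts pass over the gap between $Q_{t-1}$ and $Q_t$, one for each $j$. In round $t$, the adversary blanks these shortcuts.

Fix the coins. We claim that after round $t$, the states of the nodes in $Q_{t+1}\cup\dots\cup Q_m$ do not depend on the source bit. This holds for $t=0$. In round $t$, by induction, only messages sent from $Q_0\cup\dots\cup Q_{t-1}$ can depend on the bit. Every edge from this set to $Q_{t+1}\cup\dots\cup Q_m$ is a shortcut blanked in that round, which proves the claim.

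After fewer than $m$ rounds, the output of $x_m$ is therefore independent of the bit. For one of the two values of the bit, it is correct with probability at most $1/2$. ∎
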